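\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\dTV}{{\rm d}_{TV}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\head}[1]{\medskip\noindent{\bf\textit{#1}}.}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1.}}

\begin{document}
\title{Resampled McKean--Vlasov Equation}
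\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the resampling noise of Fleming and Viot regularises McKean--Vlasov equations in every dimension. However small the resampling rate, the perturbed equation has a solution for every bounded Borel drift, and the solution is unique in law for every bounded continuous drift. Uniqueness also holds for Borel drifts that are small compared with the square root of the rate. When the drift is Dini continuous, the semigroup sends bounded functions to Wasserstein--Lipschitz functions, with a constant of order $1/t$ that does not depend on the dimension. Unlike the rate obtained on the real line by Delarue and Hammersley, this one is not integrable. We prove that it is nevertheless optimal: in dimension two or more, no noise of finite intensity does better. The uniqueness problem is therefore critical. We solve it with a maximal regularity estimate, obtained by filtering the drift along ancestral lines. On the torus, we also obtain exponential ergodicity and propagation of chaos, uniformly in time and with a dimension-free exponent.
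\end{abstract}

\section{Introduction}

\noindent{\bf\textit{Regularisation by noise for mean-field models}}.
The Brownian motion in a McKean--Vlasov equation
\[
dX_t=b(X_t,\mu_t)\,dt+dW_t,\qquad \mu_t={\rm Law}(X_t),
\]
compensates for a lack of regularity of $b$ in space, but not in the measure argument. If $b(x,\mu)=g(\int y\,\mu(dy))$, the mean of $\mu_t$ solves $\dot m=g(m)$, and Peano's example gives a bounded continuous drift with infinitely many solutions. To obtain analogues of the theorems of Stroock and Varadhan \cite{SV} or Veretennikov \cite{Ver}, one needs a noise that makes $\mu_t$ itself random. The question is which noise to use, especially when the state space has dimension $d\geq2$.

\head{Smoothing with an integrable rate}
A natural criterion is that the semigroup of the noise should send bounded functions to Lipschitz functions for the Wasserstein distance $\cW_2$, with a constant that is integrable at $t=0$. A bounded drift is then a perturbation of lower order. Delarue and Hammersley \cite{DH} met this criterion for $d=1$. Their rearranged stochastic heat equation has rate $t^{-(1+\lambda)/2}$, where $\lambda\in(1/2,1)$. It is built on quantile functions, and the case $d\geq 2$ is left open in \cite{DH}.

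\subsection{Noises on the space of probability measures}

\noindent{\bf\textit{Noises that transport mass}}.
The equation of \cite{DH} has since been applied to gradient descents \cite{DH2} and mean-field games \cite{DO}, and combined with an idiosyncratic noise \cite{DLP}. Other smoothing and uniqueness results are due to Marx \cite{Marx1,Marx2} and to von Renesse, Wang and Wei{\ss} \cite{vRWW}. All of these concern $d=1$. In higher dimension, diffusions have been constructed from Dirichlet forms \cite{DS,RW}, and equations driven by one of them are studied in \cite{DMS}. An additive common noise can regularise a dependence on the mean \cite{CJ}.

\head{Resampling}
A much older noise comes from population genetics. In a system of $N$ particles, let each particle jump onto each other one at rate $\gamma/2$. As $N\to\infty$, one is led to the equation
\begin{equation}\label{eq:main}
d\mu_t=\Bigl(\tfrac12\Delta\mu_t-{\rm div}\bigl(b(\cdot,\mu_t)\mu_t\bigr)\Bigr)dt+dM_t,
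\qquad
d\langle M(\varphi)\rangle_t=\gamma\bigl(\mu_t(\varphi^2)-\mu_t(\varphi)^2\bigr)dt,
\end{equation}
which we call the resampled McKean--Vlasov equation. For $b=0$, it defines the Fleming--Viot process with Brownian mutation. Its finite state version restores uniqueness in mean-field games \cite{BCCD}.

In continuous space, there are two apparent obstacles. First, Dawson's Girsanov theorem \cite{Dawson} does not apply, because ${\rm div}(b\mu)$ is in general not absolutely continuous with respect to $\mu$. The uniqueness theorems we know of for interacting spatial motions in dimension $d\geq2$, which go back to Perkins \cite{Perkins} and to Donnelly and Kurtz \cite{DK}, assume Lipschitz coefficients. Second, the constants in Stannat's smoothing estimates \cite{Stannat} may blow up exponentially in small time. This is why resampling is set aside in \cite{DH}.

\subsection{Our contribution}

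\noindent{\bf\textit{Description of the results}}.
We work on $\R^d$ or on the torus $\T^d$, with $d\geq 1$ and $\gamma>0$ arbitrary.

The main statement is Theorem \ref{thm:wp}. Equation \eqref{eq:main} has a solution for every bounded Borel drift. \emph{The solution is unique in law for every bounded continuous drift}, with no condition on the modulus of continuity or on the initial measure. It is also unique for every Borel drift with $|b|\leq\sqrt\gamma/10$.

Theorem \ref{thm:smoothing} concerns smoothing. If $b$ is Dini continuous, the transition probabilities satisfy, in small time,
\begin{equation}\label{eq:intro}
\dTV\bigl(P_t(\mu,\cdot),P_t(\nu,\cdot)\bigr)\leq\frac{36}{\sqrt\gamma\,t}\,\cW_2(\mu,\nu).
\end{equation}
Theorem \ref{thm:barrier} shows that the order $1/t$ cannot be improved, for $d\geq2$, by any dynamics of \emph{finite intensity}. This class contains conditional McKean--Vlasov equations with uniformly square-integrable coefficients, resampling, and their combinations. For such dynamics, the integrability criterion can thus be met only when $d=1$. Without resampling, the rate is at best $t^{-(d+2)/4}$. For $d=1$, this exponent is the infimum of those obtained in \cite{DH}.

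Theorem \ref{thm:long} treats Dini continuous drifts on the torus. The particle system is exponentially ergodic uniformly in $N$, without any convexity or smallness assumption, and it converges to \eqref{eq:main} uniformly in time. For Lipschitz drifts and test functions, the error is at most of order $N^{-1/4}$ in every dimension. Without resampling, it can be as large as $N^{-1/d}$.

\head{Filtering the drift along the genealogy}
The population at time $t$ has about $2/(\gamma(t-s))$ ancestors at time $s$. Removing the drift along their lines by Girsanov's theorem costs an entropy of order $\int^t|b|^2(t-s)^{-1}ds$, which diverges logarithmically. However, only the endpoints of the lines are observed at time $t$. We may therefore replace the drift by any adapted process with the same integral along each line. We use a causal band-pass filter which retains, at time $s$, only the frequencies of order $1/(t-s)$. After integration in $t$, Plancherel's identity removes the logarithm. This gives a Krylov-type estimate and a maximal regularity estimate in $L^2$, both uniform in $N$ and $d$.

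\head{Comparison with the literature and further prospects}
The filter is a one-sided form of Calder\'on's reproducing formula, and it is combined with Bismut's integration by parts \cite{Bismut}. The passage from a singular integral estimate to uniqueness, by perturbation and localisation, follows \cite{SV}. Absolute continuity of the marginals of superprocesses under a change of \emph{initial condition} is due to Evans and Perkins \cite{EP}. The proof of \eqref{eq:intro} is related to the use of reflection couplings under Dini conditions in \cite{PW}. The lower bound rests on an $L^1$ form of the van Trees inequality \cite{GL}, and has a counterpart for random partitions of Euclidean space \cite{CCGGP}. Deducing propagation of chaos from the regularity of a semigroup is a known strategy \cite{DT,MM}; here it is the semigroup of the particle system that we estimate.

We do not know whether uniqueness holds for large Borel drifts, nor whether the exponent $(d+2)/4$ is attained. Our lower bound does not exclude dynamics of infinite intensity. Mean-field games are not treated.

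\head{Organisation of the paper}
Section \ref{sec:prelim} introduces the equation and the particle system. The lower bound is proved in Section \ref{sec:barrier}, existence and uniqueness in Section \ref{sec:wp}, and the smoothing estimate in Section \ref{sec:smoothing}. Section \ref{sec:long} deals with long times.

\section{Preliminary Material}\label{sec:prelim}

\subsection{Some notation}

The state space $E$ is $\R^d$ or $\T^d=\R^d/\mathbb Z^d$, with distance $|x-y|$. We write $\cP$ for the space $\cP_2(E)$ equipped with $\cW_2$, and $\mu(\varphi)$ for $\int\varphi\,d\mu$. For $x,y\in E^N$, we let
\[
m_x:=\frac1N\sum_{i=1}^N\delta_{x_i},\qquad |x-y|_N^2:=\frac1N\sum_{i=1}^N|x_i-y_i|^2,
\]
so that $\cW_2(m_x,m_y)\leq|x-y|_N$. Lipschitz constants on $E^N$ refer to $|\cdot|_N$. We write $v\cdot\nabla:=\sum_iv^i\cdot\nabla_i$.

Relative entropy is denoted by $H$. We let $\osc f:=\sup f-\inf f$ and $\dTV(P,Q):=\sup_A|P(A)-Q(A)|$. The \emph{smoothing constant} of a Markov kernel $P$ on $\cP$ is
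\[
\Lambda(P):=\sup_{\mu\neq\nu}\frac{\dTV(P(\mu,\cdot),P(\nu,\cdot))}{\cW_2(\mu,\nu)}.
\]
It is the best constant such that $\Lip(PF)\leq\Lambda(P)\osc F$ for all bounded Borel $F$.

\subsection{The equation and the particle system}

Throughout, $\gamma>0$ and $b:E\times\cP\to\R^d$ is Borel, with $|b|\leq\bar b<\infty$.

\begin{definition}
A solution to \eqref{eq:main} is a continuous $\cP$-valued process $(\mu_t)_{t\geq0}$ such that, for every $\varphi\in\cC_b^2(E)$,
\[
M_t(\varphi):=\mu_t(\varphi)-\mu_0(\varphi)-\int_0^t\mu_s\bigl(\tfrac12\Delta\varphi+b(\cdot,\mu_s)\cdot\nabla\varphi\bigr)ds
\]
is a martingale with the bracket given in \eqref{eq:main}. The initial measure may be random.
\end{definition}

A \emph{sample} of $\mu_t$ is a sequence $Z_1,Z_2,\dots$ that is i.i.d.\ with law $\mu_t$, conditionally on $\mu_t$. We write $Z=(Z_1,\dots,Z_N)$, or $Z^t$ when the time has to be specified. Let $x^{i\to j}$ be the vector $x$ with $x_j$ replaced by $x_i$, and let
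\[
Gf(x):=\frac12\sum_i\Delta_if(x)+\frac\gamma2\sum_{i\neq j}\bigl(f(x^{i\to j})-f(x)\bigr).
\]
Every solution satisfies, for $f\in\cC_b^{1,2}([0,t]\times E^N)$,
\begin{equation}\label{eq:sampling}
\E f_t(Z^t)=\E f_0(Z^0)+\int_0^t\E\Bigl[(\partial_s+G)f_s(Z^s)+\sum_ib(Z_i^s,\mu_s)\cdot\nabla_if_s(Z^s)\Bigr]ds.
\end{equation}
For tensor products, this is It\^o's formula for $\prod_i\mu_t(\varphi_i)$. The general case follows by approximation.

Given a bounded Borel $B:[0,\infty)\times E^N\to(\R^d)^N$, the \emph{Moran system} with drift $B$ is the Markov process $X$ with generator $G+B_t\cdot\nabla$. It is driven by independent Brownian motions $W^1,\dots,W^N$ and by independent Poisson processes of \emph{arrows} $i\to j$, of rate $\gamma/2$, at which $X^j$ jumps onto $X^i$. It is constructed from the driftless system by Girsanov's theorem. We denote its filtration by $(\cF_t)$. The $W^i$ remain Brownian motions when all the arrows are added to $\cF_0$.

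Following the arrows backwards from particle $i$ at time $t$ gives its ancestor $a_{s,t}(i)$ at time $s\leq t$, and
\begin{equation}\label{eq:line}
X_t^i=X_0^{a_{0,t}(i)}+\int_0^tB_s^{a_{s,t}(i)}(X_s)\,ds+\int_0^tdW_s^{a_{s,t}(i)}.
\end{equation}
We let $A_{s,t}:=\{a_{s,t}(i):1\leq i\leq N\}$. The letter $I$ denotes a uniform index, independent of the system. When $B$ does not depend on time, the semigroup is denoted by $(S_t)$. If moreover $B\in\cC_b^\infty$, then \eqref{eq:line} can be solved and differentiated path by path. In that case, for $f\in\cC_b^\infty$, the derivatives of $S_tf$ are bounded locally uniformly in time.

\subsection{Key properties of the genealogy and of the samples}

\begin{lemma}\label{lem:gen}
For $s<t$, the index $a_{s,t}(I)$ is uniform and independent of $\cF_s$. If $y_1,\dots,y_N$ are non-negative and $\cF_s$-measurable, then
\begin{equation}\label{eq:gen}
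\E\sum_{j\in A_{s,t}}y_j\leq\Bigl(1+\frac2{\gamma(t-s)}\Bigr)\E\,y_I.
\end{equation}
\end{lemma}

\begin{proof}
The arrows in $(s,t]$ are independent of $\cF_s$, and their law is invariant under relabelling. This gives the first claim, and $\bP(j\in A_{s,t}|\cF_s)=\E|A_{s,t}|/N$. The process $r\mapsto|A_{t-r,t}|$ is Kingman's death process \cite{Kingman}, which jumps from $k$ to $k-1$ at rate $\gamma k(k-1)/2$. By Jensen's inequality, its mean $n$ satisfies $\dot n\leq-\gamma(n-1)^2/2$. Hence $n(r)\leq1+2/(\gamma r)$.
\end{proof}

\begin{lemma}\label{lem:sample}
Let $(\mu_t)$ be a solution and let $B_t^i(Z):=\E[b(Z_i,\mu_t)\,|\,Z]$. For every $t$, the law of $Z^t$ is the law at time $t$ of the Moran system with drift $B$ started from $Z^0$.
\end{lemma}

\begin{proof}
Let $(S_t^0)$ be the driftless semigroup. By \eqref{eq:sampling} and by It\^o's formula respectively, both families of laws solve
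\[
\rho_t(f)=\rho_0(S_t^0f)+\int_0^t\rho_s\bigl(B_s\cdot\nabla S_{t-s}^0f\bigr)ds,\qquad f\in\cC_b^\infty.
\]
Given the arrows, shifting $X_0$ by a vector $D$ has the same effect at time $r$ as adding the drift $D_{a_{0,s}(j)}/r$ to each $W^j$. The Cameron--Martin theorem thus yields $\|\nabla S_r^0f\|_\infty\leq C_Nr^{-1/2}\|f\|_\infty$. The total variation distance $\delta_t$ between the two laws then satisfies $\delta_t\leq C\int_0^t(t-s)^{-1/2}\delta_s\,ds$, so it vanishes.
\end{proof}

The next statement is classical. We recall why it holds in the topology of $\cW_2$.

\begin{lemma}\label{lem:tight}
Fix the law of $\mu_0$. The solutions associated with all drifts bounded by $\bar b$ form a tight family. So do the processes $(m_{X_t})_{t\geq0}$, $N\geq1$, where $X$ has drift $B^i(x)=b(x_i,m_x)$ and starts from a sample of $\mu_0$. If $b$ is continuous, every limit point of the latter as $N\to\infty$ solves \eqref{eq:main}.
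\end{lemma}

\begin{proof}
With probability close to one, $\mu_0$ lies in a compact subset of $\cP$, on which $|x|^2$ is uniformly integrable. Choose a smooth $V\geq1$ with $V(x)/|x|^2\to\infty$ at infinity and $|\nabla V|+|\Delta V|\leq CV$, such that $\nu(V)$ is bounded on this subset. (On the torus, take $V=1$.) Given the initial condition, $e^{-C't}\mu_t(V)$ and $e^{-C't}m_{X_t}(V)$ are supermartingales. Since the sets $\{\nu:\nu(V)\leq R\}$ are compact in $\cP$, compact containment holds.

For $\varphi\in\cC_b^2$, the semimartingale $m_{X_t}(\varphi)$ has the drift prescribed by \eqref{eq:main}, the prescribed bracket up to $O(1/N)$, and jumps of size $O(1/N)$. Tightness of both families follows from Jakubowski's criterion \cite{Jak}, and the limit points are continuous. If $b$ is continuous, the drift and the bracket are bounded continuous functions of the measure, so they pass to the limit.
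\end{proof}

\section{A Lower Bound for All Noises of Finite Intensity}\label{sec:barrier}

This section concerns general dynamics on $\cP$ and is independent of the following ones.

\begin{definition}\label{def:intensity}
A Markov semigroup $(P_t)$ on $\cP$ has \emph{intensity at most $K$} if the following holds for every $\mu\in\cP$. There are a process $(\mu_t)_{0\leq t\leq1}$ starting from $\mu$, with marginals $P_t(\mu,\cdot)$, and a progressively measurable process $(\xi_t)$ of non-negative measures on $E$ with $\E\,\xi_t(E)\leq K$, such that, for all $\varphi\in\cC_c^\infty(E)$,
\[
\mu_t(\varphi)=\mu(\varphi)+\int_0^t\alpha_s(\varphi)\,ds+M_t(\varphi).
\]
Here $M(\varphi)$ is a c\`adl\`ag square-integrable martingale and, with $\iota=1$,
\begin{equation}\label{eq:intensity}
|\alpha_s(\varphi)|\leq\xi_s(E)\|\varphi\|_{\cC^2},\qquad
d\langle M(\varphi)\rangle_s\leq\bigl[\xi_s(|\nabla\varphi|)\,\mu_s(|\nabla\varphi|)+\iota\,\xi_s(\varphi^2)\bigr]ds.
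\end{equation}
The semigroup is \emph{of transport type} if this holds with $\iota=0$.
\end{definition}

The basic example of transport type is the conditional law $\mu_t={\rm Law}(X_t|W^0)$ of
\begin{equation}\label{eq:cmkv}
dX_t=b(X_t,\mu_t)\,dt+\sigma(X_t,\mu_t)\,dW_t+\sigma^0(X_t,\mu_t)\,dW_t^0,
\end{equation}
where the common noise $W^0$ may be cylindrical. By the Cauchy--Schwarz inequality, one can take $\xi_t=(|b|+|\sigma|^2+|\sigma^0|^2)\mu_t$, with Hilbert--Schmidt norms. No regularity of the coefficients is involved. Adding resampling amounts to adding $\gamma\mu_t$ to $\xi_t$, with $\iota=1$.

\begin{theorem}\label{thm:barrier}
There is $c=c(d,K)>0$ such that every semigroup of intensity at most $K$ satisfies, for $0<t\leq c$,
\[
\Lambda(P_t)\geq c\,t^{-3/4}\quad\text{if }d=1,\qquad\qquad \Lambda(P_t)\geq c\,t^{-1}\quad\text{if }d\geq2.
\]
If it is of transport type, then $\Lambda(P_t)\geq c\,t^{-(d+2)/4}$.
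\end{theorem}

The idea is to encode many phases in the initial measure, and to check that most of them can still be read at time $t$. The first lemma says that a strongly smoothing kernel does not allow this.

\begin{lemma}\label{lem:phases}
Equip $\Theta=(\R/2\pi\mathbb Z)^N$ with the Euclidean distance and the uniform probability $d\theta$. Let $(Q_\theta)$ be probability measures on a Polish space with $\dTV(Q_\theta,Q_{\theta'})\leq L|\theta-\theta'|$. Then, for complex Borel functions $w_1,\dots,w_N$ bounded by $1$,
\[
\frac1N\sum_j\int_\Theta{\rm Re}\bigl(e^{-{\rm i}\theta_j}Q_\theta(w_j)\bigr)d\theta\leq\sqrt{2\pi}\,L.
\]
\end{lemma}

\begin{proof}
Disintegrate $d\theta\,Q_\theta(dy)=Q(dy)\,q_y(d\theta)$. After a mollification in $\theta$, which does not increase $L$, we may assume that $Q_\theta(dy)=p(\theta,y)Q(dy)$ with $p$ smooth in $\theta$. Then $\int|v\cdot\nabla_\theta p|\,dQ\leq2L|v|$ for all $v\in\R^N$. Averaging over a standard Gaussian vector $v$ gives $\int|\nabla_\theta p|\,dQ\leq\sqrt{2\pi N}\,L$.

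The vector field $V_j={\rm Im}(e^{-{\rm i}\theta_j}w_j(y))$ satisfies $|V|\leq\sqrt N$ and $-{\rm div}_\theta V=\sum_j{\rm Re}(e^{-{\rm i}\theta_j}w_j)$. By integration by parts, the sum in the statement equals $\iint V\cdot\nabla_\theta p\,dQ\,d\theta$, which is at most $\sqrt{2\pi}\,NL$.
\end{proof}

Fix integers $1\leq k\leq d$ and $n\geq1$. Cut the cube $[0,1)^k\times\{0\}^{d-k}$ into $N=n^k$ cells of side $1/n$. For $\theta\in\Theta$, let $\mu^\theta$ have density
\[
1+\tfrac12\cos(2\pi nx_1-\theta_j)\quad\text{on the $j$th cell},
\]
with respect to the $k$-dimensional Lebesgue measure. On a segment that crosses the $j$th cell in the first direction, the densities of $\mu^\theta$ and $\mu^{\theta'}$ are at least $1/2$ and have the same integral. Their primitives differ by at most $|\theta_j-\theta_j'|/(2\pi n)$. Monotone transport along these segments gives
\begin{equation}\label{eq:Wtheta}
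\cW_2(\mu^\theta,\mu^{\theta'})\leq n^{-1-k/2}|\theta-\theta'|.
\end{equation}
Let $O=(0,1)^k\times(-\frac12,\frac12)^{d-k}$. Choose $\chi,\psi\in\cC_c^\infty(O)$ with values in $[0,1]$, such that the integral of $\chi$ over $(0,1)^k\times\{0\}^{d-k}$ is at least $23/24$ and $\psi=1$ on the support of $\chi$. Let $\varphi=4\chi e^{2\pi{\rm i}x_1}$. Denote by $O_j,\varphi_j,\psi_j$ the copies of $O,\varphi,\psi$ rescaled in space to the $j$th cell. The sets $O_j$ are disjoint, and
\begin{equation}\label{eq:decode}
|N\mu^\theta(\varphi_j)-e^{{\rm i}\theta_j}|\leq4\cdot\tfrac32\cdot\tfrac1{24}=\tfrac14.
\end{equation}

\begin{proposition}\label{prop:uncertainty}
Let $P$ be a Markov kernel on $\cP$ such that, for all $\theta$,
\begin{equation}\label{eq:readable}
\frac1N\sum_jP\bigl(\mu^\theta,\{\nu:N|\nu(\varphi_j)-\mu^\theta(\varphi_j)|>\tfrac14\}\bigr)\leq\frac16.
\end{equation}
Then $\Lambda(P)\geq n^{1+k/2}/11$.
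\end{proposition}

\begin{proof}
Let $w_j(\nu)$ be the projection of $N\nu(\varphi_j)$ onto the unit disc. By \eqref{eq:decode}, we have ${\rm Re}(e^{-{\rm i}\theta_j}w_j)\geq1/2$ outside the event in \eqref{eq:readable}. With $Q_\theta=P(\mu^\theta,\cdot)$, the left-hand side in Lemma \ref{lem:phases} is thus at least $\frac12\cdot\frac56-\frac16=\frac14$. We conclude by \eqref{eq:Wtheta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
Take $k=d$ if $\iota=0$ and $k=\min(d,2)$ if $\iota=1$, so that $\iota N\leq n^2$. Start the process from $\mu^\theta$, and treat real and imaginary parts separately. Let
\[
U_j=N\int_0^t\bigl(|\alpha_s(\varphi_j)|+|\alpha_s(\psi_j)|\bigr)ds,\qquad
V_j=Nn^2\int_0^t\xi_s(O_j)\,ds,\qquad
Y_j=N\sup_{s\leq t}\mu_s(\psi_j),
\]
and let $J$ be an independent uniform index. The map $\alpha_s$ is linear, by uniqueness of the decomposition. For all choices of signs, $\sum_j\pm\varphi_j$ and $\sum_j\pm\psi_j$ have $\cC^2$ norm at most $Cn^2$. Hence $\E U_J+\E V_J\leq CKn^2t$.

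The process $\mu_s(\psi_j)$ is dominated by the submartingale $\mu^\theta(\psi_j)+\int_0^s|\alpha_r(\psi_j)|dr+M_s(\psi_j)$, which is therefore non-negative. Doob's inequality gives $\bP(Y_J>R)\leq(1+\E U_J)/R$. Finally, \eqref{eq:intensity} and $\iota N\leq n^2$ give
\[
N^2\langle M(\varphi_j)\rangle_t\leq C(Y_j+1)V_j.
\]
As $n^2t\to0$, both $U_J$ and $N^2\langle M(\varphi_J)\rangle_t$ thus tend to $0$ in probability, at a rate that depends only on $d$ and $K$. By Lenglart's inequality, so does $NM_t(\varphi_J)$. Hence $P_t$ satisfies \eqref{eq:readable} whenever $n^2t\leq c_0(d,K)$. It remains to choose $n=\lfloor(c_0/t)^{1/2}\rfloor$.
\end{proof}

\begin{remark}
Since $\sum_j|\nu(\varphi_j)-\mu^\theta(\varphi_j)|\leq Cn\cW_2(\nu,\mu^\theta)$, Proposition \ref{prop:uncertainty} also applies without any semimartingale structure. Any kernel that moves the measures on the unit cube with density in $[1/2,3/2]$ by a mean distance at most $\varepsilon$ has $\Lambda(P)\geq c\,\varepsilon^{-1-d/2}$, for small $\varepsilon$.
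\end{remark}

\section{Maximal Regularity and Well-posedness}\label{sec:wp}

We use the following condition for uniqueness.
\begin{itemize}
\item[({\bf U})] Every $\mu\in\cP$ has an open neighbourhood $\mathcal O$ for which there is $b_0\in\cC_b^\infty(E;\R^d)$ with
\[
\nu\bigl(|b(\cdot,\nu)-b_0|^2\bigr)\leq\gamma/100,\qquad\nu\in\mathcal O.
\]
\end{itemize}
Every bounded continuous $b$ satisfies ({\bf U}), whatever $\gamma>0$. Indeed, $\cC_c^\infty$ is dense in $L^2(\mu)$, and the left-hand side is continuous in $\nu$. One may also add to such a drift any bounded Borel $\beta$ with $\sup_\nu\nu(|\beta(\cdot,\nu)|^2)<\gamma/100$.

\begin{theorem}\label{thm:wp}
Let $b$ be bounded and Borel, and fix any initial law on $\cP$.
\begin{enumerate}
\item Equation \eqref{eq:main} has a solution. If $\Pi_t$ is the law at time $t$ of any solution, and $\Pi_t^0$ that of the solution with $b=0$, then
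\begin{equation}\label{eq:krylov}
\int_0^TH(\Pi_t\,|\,\Pi_t^0)\,dt\leq17\Bigl(T+\frac2\gamma\Bigr)T\,\bar b^2,\qquad T>0.
\end{equation}
\item Under {\rm({\bf U})}, the solution is unique in law. This covers every bounded continuous drift, and every Borel drift with $\bar b\leq\sqrt\gamma/10$.
\end{enumerate}
\end{theorem}

Under ({\bf U}), the solutions therefore define a Markov semigroup $(P_t)$ on $\cP$, see \cite[Section 4.4]{EK}. When $b$ is continuous, the empirical measures in Lemma \ref{lem:tight} converge in law to the solution.

\subsection{A causal filter along ancestral lines}

Let
\[
\kappa:=\frac{\mathbf 1_{[1,2]}-\mathbf 1_{(2,3]}}{\log(4/3)},\qquad\kappa_\tau(r):=\frac1\tau\kappa\Bigl(\frac r\tau\Bigr).
\]
With $\hat\kappa(\zeta)=\int e^{-{\rm i}\zeta u}\kappa(u)du$, and using $\int_0^\infty x^{-3}\sin^4x\,dx=\log2$, we have
\begin{equation}\label{eq:kappa}
\int_1^3\kappa(u)\frac{du}u=1,\qquad\int_0^\infty|\hat\kappa(\zeta)|^2\frac{d\zeta}\zeta=\frac{4\log2}{\log^2(4/3)}<34.
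\end{equation}
Consider a Moran system with any drift, and an $(\cF_s)$-progressively measurable process $v=(v^1,\dots,v^N)$ with
\[
\|v\|^2:=\E\int_0^T|v_s|_N^2\,ds<\infty.
\]
The history of $v$ along the line of particle $j$ at time $s$ is $\mathbf v^{j,s}(r):=v_r^{a_{r,s}(j)}$ for $0\leq r\leq s$. We extend it by zero, and denote by $\mathbf V^{j,s}$ its primitive vanishing at $0$. For $s\leq t\leq T$, we define
\begin{equation}\label{eq:filter}
\begin{split}
g_{s,t}^j&:=\int_1^3\kappa(u)\,\mathbf v^{j,s}\bigl(t-u(t-s)\bigr)du,\\
z_{s,t}^j&:=\mathbf V^{j,s}(s)-\int_1^3\kappa(u)\,\mathbf V^{j,s}\bigl(t-u(t-s)\bigr)\frac{du}u.
\end{split}
\end{equation}
Both are $\cF_s$-measurable. Note that $t-u(t-s)\leq s$ for $u\geq1$.

\begin{lemma}\label{lem:filter}
For every $i$, and with $a_s:=a_{s,t}(i)$,
\begin{equation}\label{eq:reproduce}
z_{s,t}^{a_s}=\int_0^s\bigl(v_r^{a_r}-g_{r,t}^{a_r}\bigr)dr\quad\text{for }s\leq t,\qquad\text{and}\qquad z_{t,t}^i=0.
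\end{equation}
Moreover,
\begin{align}
\int_0^T\E\int_0^t\sum_{j\in A_{s,t}}|g_{s,t}^j|^2\,ds\,dt&\leq34\Bigl(T+\frac2\gamma\Bigr)\|v\|^2,\label{eq:g}\\
\int_0^T\E\int_0^t\sum_{j\in A_{s,t}}|z_{s,t}^j|^2\,ds\,dt&\leq32\,T^2\Bigl(T+\frac2\gamma\Bigr)\|v\|^2.\label{eq:z}
\end{align}
\end{lemma}

\begin{proof}
\step{First step}
The history $\mathbf v^{a_s,s}$ is the restriction of $\mathbf v^{i,t}$ to times before $s$. For $j=a_s$, we may thus use the fixed functions $\mathbf v^{i,t}$ and $\mathbf V^{i,t}$ in \eqref{eq:filter}. Differentiating the second line in $s$ gives $v_s^{a_s}-g_{s,t}^{a_s}$. That line vanishes at $s=0$, because $\mathbf V^{i,t}$ vanishes on $(-\infty,0]$. It vanishes at $s=t$ by \eqref{eq:kappa}.

\step{Second step}
Let $\mathbf v:=\mathbf v^{I,T}$. By Lemma \ref{lem:gen}, $\E\|\mathbf v\|_{L^2(\R)}^2=\|v\|^2$, and $\mathbf v^{I,s}$ has the law of the restriction of $\mathbf v$ to times before $s$. Therefore, with $\tau=t-s$,
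\[
\E|g_{s,t}^I|^2=\E|(\kappa_\tau*\mathbf v)(t)|^2,\qquad
\E|z_{s,t}^I|^2\leq16\,\E\Bigl(\int_{t-3\tau}^{t-\tau}|\mathbf v(r)|\,dr\Bigr)^2,
\]
where the second bound uses \eqref{eq:kappa} and $\int|\kappa(u)|du/u\leq4$. The factor in \eqref{eq:gen} is at most $(T+2/\gamma)/\tau$. The left-hand side of \eqref{eq:g} is thus at most
\[
\Bigl(T+\frac2\gamma\Bigr)\E\int_0^\infty\|\kappa_\tau*\mathbf v\|_{L^2(\R)}^2\frac{d\tau}\tau
=\Bigl(T+\frac2\gamma\Bigr)\|v\|^2\int_0^\infty|\hat\kappa(\zeta)|^2\frac{d\zeta}\zeta,
\]
by Plancherel's identity. By Young's inequality, the left-hand side of \eqref{eq:z} is at most $(T+2/\gamma)\|v\|^2\int_0^T64\tau\,d\tau$.
\end{proof}

\subsection{The entropy estimate and existence}

\begin{proof}[Proof of item 1 in Theorem \ref{thm:wp}]
\step{First step}
Consider any solution, and let $X$ be the Moran system given by Lemma \ref{lem:sample}. Apply the filter to $v_s=B_s(X_s)$. For a fixed $t$, let
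\[
h_s^j:=\int_0^sg_{r,t}^j\mathbf 1_{\{j\in A_{r,t}\}}dr.
\]
By \eqref{eq:line} and \eqref{eq:reproduce}, $X_t$ is the value at time $t$ of the \emph{driftless} system with the same initial condition and arrows, driven by $W+h$.

Given the arrows, $\dot h$ is bounded and adapted. By Girsanov's theorem and the data processing inequality, the entropy of the law of $X_t$ relative to that of the driftless system is at most $\frac12\E\int_0^t\sum_j|\dot h_s^j|^2ds$. By Lemma \ref{lem:sample}, these two laws are those of $N$-samples under $\Pi_t$ and $\Pi_t^0$. (That lemma also shows that $\Pi_t^0$ is uniquely determined.) We integrate in $t$ and use \eqref{eq:g}. Since $m_Z\to\mu_t$ as $N\to\infty$, lower semicontinuity of the entropy and Fatou's lemma give \eqref{eq:krylov}.

\step{Second step}
Choose continuous drifts $b_n$, bounded by $\bar b$, that converge to $b$ almost everywhere for the measure $\int_0^\infty e^{-t}\nu(dx)\Pi_t^0(d\nu)\,dt$. Lemma \ref{lem:tight} provides corresponding solutions $\mu^n$, and a limit point $\mu^\infty$. Each $\mu^n$ satisfies \eqref{eq:krylov}, and so does $\mu^\infty$ by lower semicontinuity. The densities of their marginals with respect to $\Pi_t^0(d\nu)\,dt$ are thus uniformly integrable on $\cP\times[0,T]$. Consequently,
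\[
\lim_{m\to\infty}\ \sup_{n\leq\infty}\ \E\int_0^T\mu_t^n\bigl(|b_m-b|(\cdot,\mu_t^n)\bigr)dt=0.
\]
In the martingale problem for $\mu^n$, we may therefore replace $b_n$ by the continuous drift $b_m$, let $n\to\infty$, and then let $m\to\infty$. This shows that $\mu^\infty$ is a solution.
\end{proof}

\subsection{Maximal regularity}

\begin{proposition}\label{prop:maxreg}
Let $b_0\in\cC_b^\infty(E;\R^d)$. Let $(S_t)$ be the semigroup of the Moran system with drift $B^i(x)=b_0(x_i)$, and let $(\rho_t)$ be its marginals, for any initial law. There is $T_0>0$, depending only on $\gamma$ and $\|Db_0\|_\infty$, with the following property. Let $T\leq T_0$, let $u:[0,T]\times E^N\to(\R^d)^N$ be square-integrable for $\rho_t(dx)dt$, and suppose that a Borel function $w$ satisfies, for almost every $t\leq T$,
\[
\rho_t(w_tf)=\int_0^t\rho_s\bigl(u_s\cdot\nabla S_{t-s}f\bigr)ds,\qquad f\in\cC_b^\infty(E^N).
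\]
Then
\[
\int_0^T\rho_t(w_t^2)\,dt\leq\frac{81}\gamma\int_0^T\rho_t\bigl(|u_t|_N^2\bigr)dt.
\]
\end{proposition}

\begin{proof}
For a forcing $v$, define the linear response $R_t(v)\in(\R^d)^N$ as follows. Its $i$th component is $y_t$, where
\[
\dot y_s=Db_0(X_s^{a_s})\,y_s+v_s^{a_s},\qquad y_0=0,\qquad a_s=a_{s,t}(i).
\]
Take $v_s=u_s(X_s)$. Differentiating \eqref{eq:line} in the initial condition and using the Markov property at time $s$, we obtain
\[
\rho_t(w_tf)=\E\bigl[R_t(v)\cdot\nabla f(X_t)\bigr].
\]
With $g$ and $z$ as in \eqref{eq:filter}, let
\[
\dot h_s^j:=\bigl(g_{s,t}^j+Db_0(X_s^j)\,z_{s,t}^j\bigr)\mathbf 1_{\{j\in A_{s,t}\}}.
\]
By \eqref{eq:reproduce}, $s\mapsto z_{s,t}^{a_s}$ solves the linear equation above with forcing $v-\dot h$, and it vanishes at $s=t$. Hence $R_t(v)=R_t(\dot h)$.

Given the arrows, $\dot h$ is adapted. By Lemma \ref{lem:filter}, it is square-integrable for almost every $t$. Bismut's integration by parts, that is, the derivative at $\varepsilon=0$ of Girsanov's formula for $W+\varepsilon h$, gives
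\[
\rho_t(w_tf)=\E\bigl[R_t(\dot h)\cdot\nabla f(X_t)\bigr]=\E\Bigl[f(X_t)\sum_j\int_0^t\dot h_s^j\cdot dW_s^j\Bigr].
\]
Thus $w_t(X_t)$ is the conditional expectation of the stochastic integral given $X_t$, and $\rho_t(w_t^2)\leq\E\int_0^t\sum_j|\dot h_s^j|^2ds$. By \eqref{eq:g} and \eqref{eq:z},
\[
\int_0^T\rho_t(w_t^2)\,dt\leq34\Bigl(T+\frac2\gamma\Bigr)\bigl(1+T\|Db_0\|_\infty\bigr)^2\|v\|^2.
\]
The constant tends to $68/\gamma$ as $T\to0$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of item 2 in Theorem \ref{thm:wp}]
In the first two steps, we assume that ({\bf U}) holds with $\mathcal O=\cP$. We write $b=b_0+\beta$ and choose a positive bound $\bar\beta$ for $|\beta|$. Let $(\Pi_t^*)$ be the marginals of a solution with drift $b_0$ and the given initial law, and let $\rho_t$ be the law of an $N$-sample under $\Pi_t^*$. By Lemma \ref{lem:sample}, $(\rho_t)$ is as in Proposition \ref{prop:maxreg}. Expectations under $\Pi_t^*$ are denoted by $\E^*$.

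\step{First step}
We show that \emph{every} solution $(\mu_t)$ with drift $b$ has a square-integrable density with respect to $\Pi_t^*(d\nu)\,dt$ in small time.

Let $B_t^i(Z):=\E[\beta(Z_i,\mu_t)|Z]$. By Lemma \ref{lem:sample} and Girsanov's theorem, the law of $Z^t$ has a density $p_t^N$ with respect to $\rho_t$, and
\begin{equation}\label{eq:crude}
\rho_t\bigl((p_t^N)^3\bigr)\leq e^{3N\bar\beta^2t}.
\end{equation}
Applying \eqref{eq:sampling} to $f_s=S_{t-s}f$ shows that Proposition \ref{prop:maxreg} applies with $w=p^N-1$ and $u=p^NB$.

Let $Y:=\frac1N\sum_i|\beta(Z_i,\mu_t)|^2$. Given $\mu_t$, this is an average of bounded i.i.d.\ variables with mean at most $\gamma/100$. By Hoeffding's inequality, $\bP(Y>\gamma/90)\leq e^{-2cN}$ with $c=c(\gamma,\bar\beta)>0$. The inequalities of Jensen and Cauchy--Schwarz give
\[
\rho_t\bigl(|u_t|_N^2\bigr)\leq\E\bigl[p_t^N(Z)\,Y\bigr]
\leq\frac\gamma{90}\,\rho_t\bigl((p_t^N)^2\bigr)+\bar\beta^2\rho_t\bigl((p_t^N)^3\bigr)^{1/2}e^{-cN}.
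\]
Let $T:=\min(T_0,2c/(3\bar\beta^2))$. For $t\leq T$, the last term is at most $\bar\beta^2$ by \eqref{eq:crude}. Hence the finite quantity $\mathcal I_N:=\int_0^T\rho_t((p_t^N)^2)\,dt$ satisfies
\[
\mathcal I_N-T\leq\tfrac9{10}\,\mathcal I_N+81\bar\beta^2T/\gamma,
\]
so it is bounded in $N$.

Under $\E^*$, the sequence $(p_t^N(Z_1,\dots,Z_N))_N$ is a martingale. By monotone convergence, it is bounded in $L^2$ for almost every $t\leq T$. Its limit is then the density of the law of the infinite sample. Since $\mu_t$ is a function of that sample, the law of $\mu_t$ is $p_t\Pi_t^*$ for some $p$ with $\int_0^T\Pi_t^*(p_t^2)\,dt<\infty$.

\step{Second step}
Take two solutions, with densities $p$ and $p'$, and let $q=p-p'$. We subtract the two identities \eqref{eq:sampling} for $f_s=S_{t-s}f$. Proposition \ref{prop:maxreg} then applies with
\[
w_t(Z)=\E^*[q_t(\mu_t)\,|\,Z],\qquad u_t^i(Z)=\E^*[q_t(\mu_t)\beta(Z_i,\mu_t)\,|\,Z].
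\]
By Jensen's inequality and ({\bf U}), $\rho_t(|u_t|_N^2)\leq\frac\gamma{100}\Pi_t^*(q_t^2)$. As $N\to\infty$, $\rho_t(w_t^2)$ increases to $\Pi_t^*(q_t^2)$. Therefore
\[
\int_0^T\Pi_t^*(q_t^2)\,dt\leq\frac{81}{100}\int_0^T\Pi_t^*(q_t^2)\,dt,
\]
and $q=0$. By continuity, the marginals of the two solutions agree on $[0,T]$. Since $T$ does not depend on the initial law, they agree at all times. Uniqueness of the marginals for every initial law implies uniqueness in law \cite[Theorem 4.4.2]{EK}.

\step{Conclusion}
In general, cover $\cP$ by countably many sets $\mathcal O$ as in ({\bf U}). For each of them, the martingale problem with drift $b_0(x)+(b(x,\nu)-b_0(x))\mathbf 1_{\mathcal O}(\nu)$ is well posed, by item 1 and the two steps above. Its generator agrees on $\mathcal O$ with that of \eqref{eq:main}. A martingale problem that agrees with a well-posed one on each set of a countable open cover has at most one solution, by the localisation theorems in \cite[Section 4.6]{EK}.
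\end{proof}

\section{Smoothing Effect}\label{sec:smoothing}

From now on, we assume in addition:
\begin{itemize}
\item[({\bf D})] $|b(x,\mu)-b(y,\nu)|\leq\omega\bigl(|x-y|+\cW_2(\mu,\nu)\bigr)$, where $\omega$ is bounded, concave and non-decreasing, and $\int_0^1\omega(r)\,dr/r<\infty$.
\end{itemize}
We fix $t_*\in(0,1/\gamma]$ such that
\begin{equation}\label{eq:tstar}
\int_0^{\sqrt\gamma\,t_*}\omega(r)\frac{dr}r\leq\frac{\sqrt\gamma}{400}.
\end{equation}

\begin{theorem}\label{thm:smoothing}
Under {\rm({\bf D})}, the semigroup of \eqref{eq:main} satisfies
\[
\Lambda(P_t)\leq\frac{36}{\sqrt\gamma\,\min(t,t_*)},\qquad t>0.
\]
\end{theorem}

This semigroup has finite intensity. Together with Theorem \ref{thm:barrier}, this shows that for $d\geq2$ the best small-time order of $\Lambda(P_t)$, among all semigroups of finite intensity, is exactly $1/t$.

We prove the estimate for the particle system. Call a drift $B$ \emph{admissible} if it does not depend on time, $|B^i|\leq\bar b$, and
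\[
|B^i(x)-B^i(y)|\leq\omega\bigl(|x_i-y_i|+|x-y|_N\bigr).
\]
The drift $b(x_i,m_x)$ is admissible, and so are the mollifications of an admissible drift. They converge uniformly, so the transition probabilities converge in total variation by Girsanov's theorem. We may thus assume that $B\in\cC_b^\infty$. We work on $\R^d$, regarding functions on the torus as periodic.

\subsection{A coupling given the genealogy}

\begin{lemma}\label{lem:coupling}
Let $0<T\leq1/(2\gamma)$, $\ell:=\sqrt\gamma\,T/3$ and $\eta:=3\omega(\ell)/\sqrt\gamma$. Let $D=y-x$ and $\delta=|D|_N$. There are Moran systems $X$ and $Y$ with drift $B$, started from $x$ and $y$ and using the same arrows, and a random variable $\zeta\in\{-1,0,1\}$, such that
\[
Y_T^i-X_T^i=(1-\zeta)D_{a_{0,T}(i)}+\varepsilon^i,\qquad|\varepsilon^i|\leq2\bar bT,
\]
and
\[
\E[\zeta\,|\,\text{arrows}]=0,\qquad\bP(\zeta=1)\geq\Phi\Bigl(-\frac\delta{2\ell}\Bigr)\geq\frac12-\frac\delta{4\ell}.
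\]
Here $\Phi$ is the standard normal distribution function. If $\eta\leq1/4$, then also $\E|\varepsilon|_N\leq2\eta\ell+8\eta\delta$.
\end{lemma}

\begin{proof}
\step{First step}
Define a Cameron--Martin path $h$, which depends only on the arrows, by
\[
\dot h_s^j:=-\frac2T\,D_{a_{0,s}(j)}\mathbf 1_{\{j\in A_{s,T},\ s\leq T/2\}}.
\]
The integral of $\dot h$ along the line of particle $i$ at time $s\leq T$ is $-\vartheta D_{a_{0,s}(i)}$ for some $\vartheta\in[0,1]$, and $\vartheta=1$ if $s=T$. By Lemma \ref{lem:gen}, $\|h\|^2:=\sum_j\int_0^T|\dot h_s^j|^2ds$ satisfies
\[
\E\|h\|^2\leq\frac{2\delta^2}T\Bigl(1+\frac4{\gamma T}\Bigr)\leq\frac{\delta^2}{\ell^2}.
\]

\step{Second step}
Condition on the arrows. Let $\mathbb W$ and $\mathbb W_{\pm h}$ be the laws of $W$ and $W\pm h$. Choose $\zeta$ by the Metropolis rule
\[
\bP(\zeta=\pm1\,|\,W)=\frac12\min\Bigl(1,\frac{d\mathbb W_{\mp h}}{d\mathbb W}(W)\Bigr).
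\]
The law of $W$ restricted to $\{\zeta=\pm1\}$ is $\frac12(\mathbb W\wedge\mathbb W_{\mp h})$. The shifts by $\pm h$ exchange these two measures, each of which has mass $\Phi(-\|h\|/2)$. Hence $W+\zeta h$ has law $\mathbb W$, and $\zeta$ is centred. The bound on $\bP(\zeta=1)$ follows from Jensen's inequality.

Let $X$ be driven by $W$ and $Y$ by $W+\zeta h$. No adaptedness is needed, because \eqref{eq:line} is solved path by path. The formula for $Y_T-X_T$ follows from the first step, with $\varepsilon^i$ the integral of the difference of the drifts.

\step{Third step}
With $a_r=a_{r,s}(i)$, let
\[
e_s^i:=\int_0^s\omega\bigl(|Y_r^{a_r}-X_r^{a_r}|+|Y_r-X_r|_N\bigr)dr,\qquad e:=\sup_{s\leq T}\bigl(\E|e_s^I|^2\bigr)^{1/2}<\infty.
\]
Then $|\varepsilon^i|\leq e_T^i$, and $|Y_r^{a_r}-X_r^{a_r}|\leq2|D_{a_0}|+e_s^i$ for $r\leq s$. For $i=I$, each of the two terms inside $\omega$ thus has $L^2$ norm at most $2\delta+e$. By concavity, $\omega(r)\leq\omega(\ell)(1+r/\ell)$. Since $T\omega(\ell)=\eta\ell$, Minkowski's inequality gives $e\leq\eta(\ell+4\delta+2e)$. The last claim follows.
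\end{proof}

\subsection{Regularity}

\begin{proposition}\label{prop:lip}
For every $N$, every admissible $B$, every bounded Lipschitz $f$ and $0<t\leq t_*$,
\[
\Lip(S_tf)\leq\min\Bigl(\frac{36\osc f}{\sqrt\gamma\,t},\ \frac43\Lip f\Bigr).
\]
\end{proposition}

\begin{proof}
By approximation, we may take $f\in\cC_b^\infty$. Then $L(t):=\Lip(S_tf)$ is locally bounded. Say that a function $u$ has type $(\alpha,\beta)$ if $|u(x)-u(y)|\leq\alpha+\beta|x-y|_N$ for all $x,y$.

\step{First step}
Let $u$ be bounded, of type $(\alpha,\beta)$, with $\Lip u\leq L$. In the setting of Lemma \ref{lem:coupling}, with $\eta\leq1/4$, we claim that $S_Tu$ has type
\begin{equation}\label{eq:onestep}
\Bigl(\frac\alpha2+2\eta\ell L,\ \ \beta+\frac\alpha{4\ell}+8\eta L\Bigr).
\end{equation}
Indeed, $\E|u(Y_T)-u(Y_T-\varepsilon)|\leq L(2\eta\ell+8\eta\delta)$. Moreover, $Y_T-\varepsilon=X_T$ on $\{\zeta=1\}$, and $1-\zeta$ is non-negative with mean $1$ given the arrows. Therefore
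\[
\E|u(Y_T-\varepsilon)-u(X_T)|\leq\alpha\,\bP(\zeta\neq1)+\beta\bigl(\E|D_{a_{0,T}(I)}|^2\bigr)^{1/2}
\leq\alpha\Bigl(\frac12+\frac\delta{4\ell}\Bigr)+\beta\delta.
\]

\step{Second step}
Fix $t\geq0$ and $0<s\leq t_*$, and let $L:=\sup_{[t,t+s]}L(\cdot)$. We iterate \eqref{eq:onestep} from $S_tf$, with the steps $T_n=\frac s3(\frac23)^n$, $n\geq0$, whose sum is $s$. The corresponding parameters are $\ell_n=\frac19\sqrt\gamma\,s(\frac23)^n$ and $\eta_n=3\omega(\ell_n)/\sqrt\gamma$. By \eqref{eq:tstar},
\[
\sum_n\eta_n\leq\frac3{400\log(3/2)}\leq\frac1{44}.
\]
We obtain types $(\alpha_n,\beta_n)$ for which $\sigma_n:=\alpha_n/\ell_n$ satisfies
\[
\sigma_{n+1}=\tfrac34\sigma_n+3\eta_nL,\qquad\beta_{n+1}=\beta_n+\tfrac14\sigma_n+8\eta_nL.
\]
Hence $\sum_n\sigma_n\leq4\sigma_0+12L\sum_n\eta_n$. It follows that $\alpha_n\to0$ and $\sup_n\beta_n\leq\beta_0+\sigma_0+L/4$. We may start from either $(\alpha_0,\beta_0)=(\osc f,0)$ or $(0,L(t))$. Since $S_rf$ is continuous in $r$, letting $n\to\infty$ yields
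\begin{equation}\label{eq:absorb}
L(t+s)\leq\min\Bigl(\frac{9\osc f}{\sqrt\gamma\,s},\,L(t)\Bigr)+\frac14\sup_{[t,t+s]}L(\cdot).
\end{equation}

\step{Conclusion}
With $t=0$, \eqref{eq:absorb} gives $\sup_{[0,t_*]}L(\cdot)\leq\frac43L(0)$. With $t=s=r/2$, it shows that the finite number $\Sigma:=\sup_{r\leq t_*}rL(r)$ satisfies $\Sigma\leq18\gamma^{-1/2}\osc f+\Sigma/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
Let $F$ be bounded and Lipschitz on $\cP$, and let $t\leq t_*$. Apply Proposition \ref{prop:lip} to $f(x)=F(m_x)$. Integrate against $\pi^{\otimes N}$, where $\pi$ is an optimal coupling of $\mu$ and $\nu$, and let $N\to\infty$. By Lemma \ref{lem:tight} and Theorem \ref{thm:wp},
\[
|P_tF(\mu)-P_tF(\nu)|\leq\frac{36\osc F}{\sqrt\gamma\,t}\,\cW_2(\mu,\nu).
\]
Bounded Lipschitz functions suffice to compute the total variation distance. For $t>t_*$, we use the semigroup property.
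\end{proof}

\section{Ergodicity and Propagation of Chaos}\label{sec:long}

In this section, $E=\T^d$ and ({\bf D}) is in force. The constants $c,C>0$ depend only on $d$, $\gamma$, $\bar b$ and $\omega$.

\begin{theorem}\label{thm:long}
The semigroup $(P_t)$ has a unique invariant law $\Pi$, and $\dTV(P_t(\mu,\cdot),\Pi)\leq Ce^{-ct}$ for all $\mu$. The Moran system $X$ with drift $b(x_i,m_x)$ has the same property, with constants independent of $N$. If $X_0$ has law $\mu^{\otimes N}$ and $F$ is Lipschitz on $\cP$, then, for all $t>0$,
\[
\bigl|\E F(m_{X_t})-P_tF(\mu)\bigr|\leq C\Lip(F)\Bigl[\omega(N^{-1/4})+\bigl(N\min(t,1)\bigr)^{-1/4}\Bigr].
\]
\end{theorem}

For comparison, take $\gamma=0$, $b=0$, $\mu={\rm Leb}$ and $F=\cW_2(\cdot,{\rm Leb})$. The error is then at least $cN^{-1/d}$. The improvement comes from the fact that a resampled population is easy to approximate by a sample.

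\begin{lemma}\label{lem:rate}
An $N$-sample $Z$ of the solution satisfies $\E\,\cW_2^2(\mu_t,m_Z)\leq C(N\min(t,1))^{-1/2}$.
\end{lemma}

\begin{proof}
The map $\nu\mapsto\int\cW_2^2(\nu,m_x)\,\nu^{\otimes N}(dx)$ is continuous. It thus suffices to prove the bound with $\mu_t$ replaced by $m_{X_t}$, for a Moran system of arbitrary size $N'$. Let $p$ be the uniform law on $\{1,\dots,N'\}$, and let $q$ be the empirical law of $N$ independent uniform indices.

For $r\in(0,1]$, partition the indices according to their ancestor at time $(t-r)_+$. These partitions $\mathcal A_r$ are nested. Match as much of the mass of $p$ and $q$ as possible within singletons, and then within the blocks of each coarser partition in turn. This gives a coupling under which, for every $r$, the two indices are separated by $\mathcal A_r$ with probability $\frac12\sum_{A\in\mathcal A_r}|p(A)-q(A)|$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:gen},
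\begin{equation}\label{eq:blocks}
\E\sum_{A\in\mathcal A_r}|p(A)-q(A)|\leq\Bigl(\frac{\E|\mathcal A_r|}N\Bigr)^{1/2}\leq\frac1{\sqrt N}\Bigl(1+\frac2{\gamma\min(r,t)}\Bigr)^{1/2}.
\end{equation}
Let $\varrho(i,j)$ be the length of the set of $r\in(0,1]$ for which $i$ and $j$ are separated. If $\varrho(i,j)<1$, the two lines meet at time $t-\varrho(i,j)$, and \eqref{eq:line} gives
\[
\E\bigl[|X_t^i-X_t^j|^2\,\big|\,\text{arrows}\bigr]\leq C\varrho(i,j).
\]
If $\varrho(i,j)=1$, this holds because the torus is bounded. The coupling depends only on the arrows and on the sampled indices. The result therefore follows by integrating \eqref{eq:blocks} over $r\in(0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
\step{First step}
Let $B$ be smooth and admissible, and let $f$ be Lipschitz. Choose $T\leq1/(2\gamma)$ with $144\,\bar b\,T\leq\sqrt\gamma\,t_*$. Any two configurations have lifts at distance $\delta\leq\sqrt d/2$. In Lemma \ref{lem:coupling}, the event $\{\zeta=1\}$ then has probability at least $p_0:=\Phi(-\sqrt d/(4\ell))>0$. On this event, $|Y_T-X_T|_N\leq2\bar bT$, and Proposition \ref{prop:lip} gives $|S_{t_*}f(Y_T)-S_{t_*}f(X_T)|\leq\frac12\osc f$. Hence
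\[
\osc(S_{T+t_*}f)\leq(1-p_0/2)\osc f.
\]
Iterating, and using Proposition \ref{prop:lip} once more, we obtain for all $t\geq0$
\begin{equation}\label{eq:decay}
\osc(S_tf)\leq Ce^{-ct}\osc f,\qquad\Lip(S_tf)\leq Ce^{-ct}\Lip f.
\end{equation}
The first bound extends to every admissible drift, and then to $P_t$ by letting $N\to\infty$. It is a uniform contraction in total variation, which proves the two claims of ergodicity.

\step{Second step}
Let $B$ and $f$ be mollifications of $(b(x_i,m_x))_i$ and $F(m_x)$. By \eqref{eq:sampling} with $f_s=S_{t-s}f$,
\[
\bigl|\E f(Z^t)-\mu^{\otimes N}(S_tf)\bigr|\leq\int_0^t\Lip(S_{t-s}f)\,\E\bigl|\bigl(b(Z_i^s,\mu_s)-B^i(Z^s)\bigr)_i\bigr|_N\,ds.
\]
We insert \eqref{eq:decay} and remove the mollification. This gives
\[
\bigl|\E F(m_{Z^t})-\E F(m_{X_t})\bigr|\leq C\Lip(F)\int_0^te^{-c(t-s)}\,\E\,\omega\bigl(\cW_2(\mu_s,m_{Z^s})\bigr)ds.
\]
By concavity and Lemma \ref{lem:rate}, the last expectation is at most $C\min(s,1)^{-1/4}\omega(N^{-1/4})$. The integral is thus at most $C\omega(N^{-1/4})$, uniformly in $t$. Finally, Lemma \ref{lem:rate} bounds $|\E F(m_{Z^t})-P_tF(\mu)|$ by $C\Lip(F)(N\min(t,1))^{-1/4}$.
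\end{proof}

\end{document}
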